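# Near-Linear-Time Pattern Matching with More Than $\sqrt m$ Mismatches

Claude

*Autonomous unpublished manuscript*

**Abstract.** In pattern matching with mismatches, we are given a text $T$ of length $n$, a pattern $P$ of length $m$, and a threshold $k$, and we seek all fragments of $T$ at Hamming distance at most $k$ from $P$. The fastest known algorithms take $\tilde O(n+nk/\sqrt m)$ time, which is near-linear only for $k$ up to about $\sqrt m$. For combinatorial algorithms, this threshold is optimal under the Boolean Matrix Multiplication Hypothesis.

We show that $\sqrt m$ is not the true threshold once the text is polynomially longer than the pattern. There is an absolute constant $\varepsilon>0$ such that, for every fixed $\delta\in(0,1]$ and $n\ge m^{1+\delta}$, the problem is solvable deterministically in $n\cdot m^{o(1)}$ time for all $k\le m^{1/2+\varepsilon\delta}$. For every larger $k$, the running time is polynomially below $nk/\sqrt m$.

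Our main tool computes a sum of polynomially many sparse convolutions at essentially the amortized cost of one. It combines a low-rank-plus-sparse decomposition of Vandermonde matrices with a rectangular matrix product whose cost matches the size of its output.

## 1 Introduction

Few questions about strings are as basic as that of locating a pattern in a text up to a bounded number of errors. We study this question under the Hamming distance, and we ask *how many mismatches can be tolerated in near-linear time*.

#### Hamming Distance

Let $T$ denote a text of length $n$, let $P$ denote a pattern of length $m$, and let $k$ denote a threshold. Abrahamson [Abr87] computed the distances between $P$ and all length-$m$ fragments of $T$ in $\tilde O(n\sqrt m)$ time. Landau and Vishkin [LV86] found the fragments at distance at most $k$ in $\tilde O(nk)$ time. The range of near-linear running time grew to $k\le m^{1/3}$ with the work of Amir, Lewenstein, and Porat [ALP04], and to $k\le\sqrt m$ with the $\tilde O(n+k^2n/m)$-time algorithm of Clifford et al. [CFPSS16].

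Later results left this range unchanged. Gawrychowski and Uznański [GU18] achieved $\tilde O(n+nk/\sqrt m)$ time, and Chan et al. [CGKKP20, CJVX23] removed the logarithmic factors using randomization. Charalampopoulos, Kociumaka, and Wellnitz [CKW20] characterized the structure of the occurrences and derived a deterministic $O(n+n/m\cdot k^2\log\log k)$-time algorithm, together with analogues for compressed and dynamic strings.

There is a reason to expect $\sqrt m$ to be the limit. By [GU18], a combinatorial algorithm that polynomially beats $nk/\sqrt m$ for some $k\ge\sqrt m$ would yield truly subcubic combinatorial Boolean matrix multiplication. Fast matrix multiplication is known to help with *approximating* the distances [CGKKP20, CJVX23, Uzn26b]; see also [FKN26]. Whether it helps with exact distances was left open in [CJVX23].

#### Beyond the Square Root

We show that a polynomial number of additional mismatches comes essentially for free. We write $\mathrm{Occ}^H_k(P,T)$ for the set of starting positions of the $k$-mismatch occurrences of $P$ in $T$.

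**Main Theorem 1.** *There is an absolute constant $\varepsilon>0$ such that the following holds for all constants $\delta\in(0,1]$ and $\eta>0$. Given a pattern $P$ of length $m$, a text $T$ of length $n\ge m^{1+\delta}$, and a positive integer $k\le m$, we can deterministically compute $\mathrm{Occ}^H_k(P,T)$, along with the distance of each occurrence, in time*
$$O\Big(n\cdot m^{\eta}\cdot\Big(1+\frac{k}{m^{1/2+\varepsilon\delta}}\Big)\Big).$$

The constant $\varepsilon$ does not depend on $\eta$. Hence, the problem has exponent $1$ throughout the range $k\le m^{1/2+\varepsilon\delta}$. To our knowledge, no earlier algorithm has exponent $1$ for any $k=m^{1/2+\Omega(1)}$, however long the text is.

Moving the threshold requires more than a polynomial speed-up. For instance, a running time of $n\cdot(k/\sqrt m)^{0.99}$ would improve on [GU18] for all $k\gg\sqrt m$, but it would be near-linear in the same range as before. The relationship resembles that between Strassen's algorithm and Coppersmith's theorem [Cop82], by which a matrix product with a polynomially large inner dimension may cost essentially as little as its output.

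The same method applies to run-length compressible strings.

**Main Theorem 2.** *In the setting of Main Theorem 1, suppose that $P$ and every length-$m$ fragment of $T$ consist of at most $k$ runs of equal characters. Then, within the same time bound, we can compute the Hamming distances between $P$ and all length-$m$ fragments of $T$.*

These results have two limitations. The case $n=m^{1+o(1)}$ is not covered. Moreover, our value of $\varepsilon$ is extremely small, so the algorithms are of theoretical interest only.

### Technical Overview

**From Strings to Sparse Polynomials.** We follow [CFPSS16, GU18] in reducing the problem to the approximately periodic case. There, each of about $n/m$ pieces of the text requires computing a sum $\sum_c f_c\,g_c$ with one term per character $c$. The polynomials have degree $O(m)$ and $O(k)$ nonzero coefficients in total. In the critical case, there are $\sigma=k/\sqrt m$ characters with $\sqrt m$ nonzero coefficients each. Both the Fast Fourier Transform and the schoolbook method then spend about $m$ time per character. We need to process $\sigma=m^{\Omega(1)}$ characters in $m^{1+o(1)}$ time altogether.

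**Compressing the Transforms.** The Fourier transform of a sparse polynomial is dense, so we cannot afford to write down $\sigma$ transforms. Instead, we split each exponent into a constant number of digits in a base $B=m^{\Theta(\delta)}$. We then decompose the transform along one digit into a sparse matrix and a matrix of rank $B^{1-\gamma}$. As a result, the transform of $g_c$ is a sum of one sparse vector and a constant number of dense vectors. Each dense vector is *compressed* by a factor of $B^{\gamma}$ along one digit. For $\sigma\le B^{\gamma/2}$, all compressed vectors together are shorter than a single transform.

The decomposition belongs to the line of work on matrix non-rigidity started by Alman and Williams [AW17]; see also [Alm21, Kiv21]. Dvir and Liu [DL20] proved that Fourier and Toeplitz matrices are not rigid. Their bound reduces the rank by a subpolynomial factor, whereas we need a polynomial factor, so Section 3 contains a complete proof. It borrows interpolation on typical weights from [AW17] and the diagonalization trick from [DL20].

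**Never Decompressing.** It remains to expand the compressed vectors, multiply them by the transforms of the $f_c$, and sum over $c$. These three steps form a single linear map that depends only on the pattern. The map splits into independent blocks, each with $O(B^{1-\gamma/2})$ inputs and $2B$ outputs. Applying one block to all pieces of the text is a rectangular matrix product, and this is where we use a long text.

Any polynomial overhead at this point would destroy near-linearity. In particular, the limit theorem of Lotti and Romani [LR83] does not suffice. We need the *exactly* optimal exponent for an inner dimension that is only slightly smaller than the number of columns. In Section 4, we obtain it by running the analysis of Coppersmith and Winograd [CW90, Cop97] with suitable parameters. We claim no novelty for that technique, and much stronger rectangular bounds have recently appeared [Uzn26a].

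## 2 Preliminaries

**Strings.** We write $[n]:=\{0,\dots,n-1\}$, index strings from $0$, and set $d_i:=\delta_H(P,T[i\,..\,i+m))$, where $\delta_H$ denotes the Hamming distance. Thus, $\mathrm{Occ}^H_k(P,T)=\{i : d_i\le k\}$. We work in the word RAM with $\Theta(\log n)$-bit words. In $O(n\log m)$ time, we rename the characters of $P$ to elements of $[m]$ and all other characters to $m$.

**Fact 2.1** ([LV86]; see [CKW20, Sections 4.1 and 7.1]). *After $O(n)$-time preprocessing, we can compute $\min(d_i,k+1)$ for any given $i$ in $O(k)$ time.*

**Algebra.** We write $\otimes$ for the Kronecker product. Over a prime field $\mathbb F_p$, a polynomial of degree less than $B$ can be evaluated at $B$ points, or interpolated from them, using $\tilde O(B)$ operations [GG13, Chapter 10]. We also use the following classic results.

**Fact 2.2** ([Hoe63]). *If $e$ is a sum of $J$ independent random variables with values in $[0,3]$, then $\Pr[\,|e-\mathbb E e|>D/2\,]\le 2\exp(-D^2/(18J))$.*

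**Fact 2.3** ([Beh46]). *For every odd prime $M$, there is a set $\mathcal S\subseteq\mathbb Z_M$ of size $M^{1-o(1)}$ in which $u+v=2w$ implies $u=v=w$.*

**Fact 2.4** ([CW90]). *The $L$-th Kronecker power of the trilinear form*
$$\mathrm{CW}_q:=\sum_{i=1}^q(x_iy_0z_i+x_0y_iz_i+x_iy_iz_0)+x_0y_0z_{q+1}+x_0y_{q+1}z_0+x_{q+1}y_0z_0$$
*is a sum of at most $(3L+1)^2(q+2)^L$ products of three linear forms (in $x$, $y$, and $z$, respectively) with integer coefficients.*

Indeed, [CW90] expresses $\lambda^3\,\mathrm{CW}_q+O(\lambda^4)$ as a sum of $q+2$ such products over $\mathbb Z[\lambda]$. Fact 2.4 follows by extracting the coefficient of $\lambda^{3L}$ from the $L$-th power.

## 3 Structural Insights into Polynomial Evaluation

In this section, we show that evaluation at a geometric progression is the sum of a sparse map and a map of polynomially smaller rank.

**Theorem 3.1.** *There are a constant $\gamma\in(0,1)$ and a positive integer $t$ with the following property. Let $B$ denote a sufficiently large integer and let $p>3B^2$ denote a prime with $p\equiv1\pmod{4t}$. In $O(p+B^7)$ time, we can compute an element $\xi\in\mathbb F_p^*$ of order at least $2B$ and a decomposition*
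$$V=S+UC\qquad\text{of the matrix}\qquad V:=(\xi^{uv})_{u\in[2B],\,v\in[B]}$$
*such that each column of $S$ has $O(B^{1/8})$ nonzero entries and $U$ has $\rho=O(B^{1-\gamma})$ columns.*

### 3.1 Kronecker Products

We start with products of matrices whose fourth power is the identity. The saving in the rank depends on the number of factors, but not on their sizes.

**Lemma 3.2.** *Let $p\equiv1\pmod4$ denote a prime, and let $1\le D\le J$ denote integers with $D<p$. Let $W_1,\dots,W_J$ denote square matrices over $\mathbb F_p$, each with at most $\tau$ rows, that satisfy $W_i^4=I$. Suppose that $W:=W_1\otimes\dots\otimes W_J$ has $\Gamma$ rows.*

*Then, $W=S_0+L_0$, where $S_0$ has at most $2^J\tau^D$ nonzero entries in each row and each column, and $\operatorname{rank}L_0\le2\Gamma\exp(-D^2/(18J))$.*

*Proof.* Fix $\iota\in\mathbb F_p$ with $\iota^2=-1$. The polynomial $x^4-1$ has four distinct roots in $\mathbb F_p$. Hence, each $W_i$ has an eigenbasis with eigenvalues of the form $\iota^{e}$, where $e\in\{0,1,2,3\}$. Let $E_i$ denote the matrix with the same eigenbasis in which the eigenvalue $\iota^e$ is replaced by $e$. Set
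$$E:=\sum_{i=1}^J I\otimes\dots\otimes I\otimes E_i\otimes I\otimes\dots\otimes I .$$

Consider the product of the $J$ eigenbases. Each of its vectors has an integer *weight* $e=e_1+\dots+e_J$. On this vector, $E$ acts as $e$ and $W$ acts as $\iota^e$. Let $\mu$ denote the average weight. The integers within distance $D/2$ of $\mu$ are at most $D+1$ in number and are distinct modulo $p$. Thus, some polynomial $\Phi$ of degree at most $D$ satisfies $\Phi(e)=\iota^e$ for all of them. We set $S_0:=\Phi(E)$ and $L_0:=W-S_0$.

The matrix $L_0$ annihilates every basis vector whose weight is within $D/2$ of $\mu$. For a uniformly random basis vector, the values $e_1,\dots,e_J$ are independent. Hence, Fact 2.2 yields the rank bound.

Finally, $\Phi(E)$ is a linear combination of Kronecker products in which at most $D$ factors differ from the identity. Thus, an entry of $S_0$ is nonzero only if its row and column indices differ in at most $D$ of the $J$ coordinates. This leaves at most $\binom JD\tau^D\le2^J\tau^D$ entries in each row and each column. ∎

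### 3.2 Hankel and Vandermonde Matrices

Next, we embed a Hankel matrix into a convolution over a product of small groups. Avoiding carries costs a factor of $2$ per digit. We make up for this loss by composing each digit of many prime moduli, each of which contributes a factor in Lemma 3.2.

Fix $\kappa:=36\cdot65^2$ distinct primes $t_1,\dots,t_\kappa$ between $2^{64}$ and $2^{65}$, and set
$$t:=t_1\cdots t_\kappa,\qquad b:=(t+1)/2,\qquad\gamma:=1/\log_2b .$$

**Lemma 3.3.** *Let $B$ and $p$ be as in Theorem 3.1. Every matrix of the form $H=(\phi(u+v))_{u,v\in[2B]}$ over $\mathbb F_p$ is the sum of a matrix with $O(B^{1/8})$ nonzero entries per column and a matrix of rank $O(B^{1-\gamma})$. We can compute the two summands in $O(p+B^7)$ time.*

*Proof.* Let $a$ denote the smallest integer with $b^a\ge2B$, so that $b^a=O(B)$. Consider the group $G:=\mathbb Z_t^a$, whose size is $\Gamma=t^a\le2^ab^a=O(B^2)$.

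Map each $u\in[2B]$ to the vector $\bar u\in G$ of its base-$b$ digits. Two digits sum to at most $t-1$, so $\bar u+\bar v$ determines $u+v$. Consequently, $H$ is a submatrix of $\bar H=(\bar\phi(x+y))_{x,y\in G}$ for some function $\bar\phi:G\to\mathbb F_p$.

By the Chinese Remainder Theorem, $G$ is a product of $J:=\kappa a$ cyclic groups, each of some order $t_i$. As $p\equiv1\pmod{4t}$, the field contains a primitive $t_i$-th root of unity $\zeta_i$. By quadratic reciprocity, it also contains a square root of $t_i$. The symmetric matrix $(\zeta_i^{xy}/\sqrt{t_i})_{x,y\in[t_i]}$ squares to the permutation matrix of $x\mapsto-x$, so its fourth power is $I$.

Let $W$ denote the Kronecker product of these matrices over all $J$ cyclic factors. Up to a scalar, $W$ is the character table of $G$. Expanding $\bar\phi$ in characters thus gives $\bar H=W\Lambda W$ for a diagonal matrix $\Lambda$.

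We apply Lemma 3.2 with $\tau:=2^{65}$ and $D:=\lceil J/65\rceil$; observe that $D=O(\log B)<p$. The resulting decomposition $W=S_0+L_0$ yields
$$\bar H=S_0\Lambda S_0+(L_0\Lambda W+S_0\Lambda L_0).$$

The matrix $S_0$ has at most $2^J\tau^D\le2^{65}4^J$ nonzero entries per column. As $\Gamma\ge2^{64J}$, the first summand has $O(16^J)=O(\Gamma^{1/16})=O(B^{1/8})$ nonzero entries per column.

Further, we have $D^2/(18J)\ge J/(18\cdot65^2)=2a$. Hence, the second summand has rank at most
$$4\Gamma\exp(-2a)\le4\cdot2^ab^a\cdot4^{-a}=4(b^a)^{1-\gamma}=O(B^{1-\gamma}).$$
Both bounds carry over to the submatrix $H$.

For the running time, we find the required roots by exhaustive search in $O(p)$ time. The remaining work is dominated by $O(\log B)$ products of $\Gamma\times\Gamma$ matrices. ∎

*Proof of Theorem 3.1.* Fewer than $2B^2$ elements of $\mathbb F_p^*$ have order below $2B$, so we find $\xi$ by trial in $O(B^3)$ time. As in Bluestein's algorithm [Blu70], we use the identity
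$$uv=\tbinom{u+v}2-\tbinom u2-\tbinom v2 .$$
It shows that $V$ arises from the Hankel matrix $(\xi^{\binom{u+v}2})_{u,v\in[2B]}$ by deleting columns and rescaling rows and columns. None of these operations increases the rank or the number of nonzero entries in a column. Hence, Lemma 3.3 provides $S$, and Gaussian elimination factors $V-S$ as $UC$. ∎

## 4 Rectangular Matrix Products at the Cost of Their Output

In this section, we prove that a sufficiently tall matrix product has the optimal exponent whenever its inner dimension is polynomially smaller than its number of columns.

**Theorem 4.1.** *For every $\gamma'\in(0,1)$, there is a constant $K\ge1$ such that the following holds for every $\eta>0$. If $Y=O(X^{1-\gamma'})$, then we can multiply an $h\times Y$ matrix by a $Y\times X$ matrix over $\mathbb F_p$ using $O((h+X^K)X^{1+\eta})$ operations. The algorithm and the hidden constant do not depend on $p$.*

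Fix a positive integer $d$ with $d/(d+1)\ge1-\gamma'$, and set $q:=9^{2d+1}$. For a growing integer $N$, define
$$h_0:=q^{(qd-d-1)N},\qquad Y_0:=q^{dN},\qquad X_0:=q^{(d+1)N}.$$

**Lemma 4.2.** *For some $\nu\ge1$, there is a bilinear algorithm with integer coefficients that computes $\nu$ independent products of an $h_0\times Y_0$ matrix by a $Y_0\times X_0$ matrix using $\nu\cdot h_0X_0\cdot2^{o(N)}$ multiplications.*

*Proof.* Assign *level* $0$ to the index $0$, level $1$ to the indices $1,\dots,q$, and level $2$ to the index $q+1$. In every term of $\mathrm{CW}_q$, the three levels sum to $2$. We take the Kronecker power with $L:=(q+2)dN$ factors, and we group its variables into *blocks* according to their sequences of levels. We keep the following blocks and set all other variables to zero:

- the $x$-blocks with $(2d+1)N$ zeros and otherwise ones;
- the $y$-blocks with $(2d+1)N$ ones and otherwise zeros;
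- the $z$-blocks with $dN$ zeros, $dN$ twos, and otherwise ones.

A *triple* consists of kept blocks $I_x,I_y,I_z$ with $I_x+I_y+I_z=(2,\dots,2)$. In every triple, the level patterns $(0,0,2)$ and $(1,1,0)$ occur $dN$ times each. Thus, $(0,1,1)$ occurs $(d+1)N$ times and $(1,0,1)$ occurs $(qd-d-1)N$ times. Consequently, the terms of each triple form one matrix product of the claimed shape.

Let $n_x,n_y,n_z$ denote the numbers of kept blocks. Each $z$-block lies in $\Delta:=\binom{qdN}{(d+1)N}$ triples.

**Claim 4.3.** *Every block lies in at most $\Delta$ triples.*

*Proof.* Our choice of $q$ ensures that
$$n_x=n_y=\binom L{(2d+1)N}\ge\Big(\frac{q+2}3\Big)^{(2d+1)N}\ge\big(3(q+2)\big)^{2dN}\ge\binom L{dN}^2\ge n_z .$$
By symmetry, each $x$-block and each $y$-block lies in $n_z\Delta/n_x\le\Delta$ triples. ◁

**Claim 4.4.** *We can set further blocks to zero so that $\nu\ge n_z2^{-o(N)}$ triples remain, no two of which share a block.*

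*Proof.* Pick a prime $M\in[6\Delta,12\Delta]$ and a set $\mathcal S$ from Fact 2.3. For uniformly random $w\in\mathbb Z_M^L$ and $\alpha,\beta\in\mathbb Z_M$, hash the three kinds of blocks to
$$\alpha+\langle w,I_x\rangle,\qquad\beta+\langle w,I_y\rangle,\qquad\tfrac12\big(\alpha+\beta+\langle w,(2,\dots,2)-I_z\rangle\big).$$
A triple *survives* if all three of its hashes lie in $\mathcal S$. The third hash is the average of the first two, so the hashes of a surviving triple coincide. Hence, a fixed triple survives with probability $|\mathcal S|/M^2$. Conditioned on this event, $w$ is still uniform.

Consider another triple that shares a block with the fixed one. It has a different $x$-block or a different $y$-block. It can survive as well only if $w$ is orthogonal to the difference of these two blocks, which happens with probability $1/M$. By Claim 4.3, with conditional probability at least $1-3\Delta/M\ge1/2$, no such triple survives. In that case, we call the fixed triple *isolated*.

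The expected number of isolated triples is at least $n_z\Delta|\mathcal S|/(2M^2)=n_z2^{-o(N)}$. We fix a choice that attains the expectation and keep only the blocks of the isolated triples. Any triple made of these blocks survives and shares a block with an isolated triple, so it equals that triple. ◁

Finally, $n_zq^{qdN}=n_zh_0X_0$ is the largest term in the multinomial expansion of $(1+q+1)^L$, which has at most $(L+1)^2$ terms. By Fact 2.4, the number of multiplications is therefore at most
$$(3L+1)^2(q+2)^L\le n_zh_0X_0\cdot2^{o(N)}\le\nu\cdot h_0X_0\cdot2^{o(N)}.\qquad∎$$

*Proof of Theorem 4.1.* Set $K:=(qd-d-1)/(d+1)$, so that $h_0=X_0^K$ and $Y_0\ge X_0^{1-\gamma'}$. Given $\eta$, fix $N$ so large that Lemma 4.2 uses at most $\nu R$ multiplications for an integer $R\le h_0X_0^{1+\eta/2}$. The resulting bilinear algorithm has constant size.

Let $c_j$ denote the cost of $\nu$ products of shape $h_0^j\times Y_0^j\times X_0^j$. We apply the bilinear algorithm to block matrices and group the recursive products into $R$ batches of $\nu$. As $Y_0\le X_0\le h_0$, this yields
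$$c_j\le R\,c_{j-1}+O\big((h_0X_0)^j\big),\qquad\text{and thus}\qquad c_j=O\big((h_0X_0^{1+\eta})^j\big).$$
Now, choose the smallest $j$ with $X_0^j\ge X$. Splitting the rows into groups of $h_0^j=\Theta(X^K)$ and the inner dimension into $O(1)$ parts completes the proof. ∎

## 5 Algorithm: Sums of Sparse Convolutions

In this section, we combine Theorems 3.1 and 4.1. The running time that we obtain does not depend on the number $\sigma$ of summands.

**Theorem 5.1** (`SparseSums`). *There is a constant $\varepsilon\in(0,1/4]$ such that the following holds for all constants $\delta\in(0,1]$ and $\eta>0$. Let $N$ denote a sufficiently large integer, let $p\in(N,2N]$ denote a prime with $p\equiv1\pmod{4t}$, and let $\sigma\le N^{2\varepsilon\delta}$.*

*Suppose that we are given polynomials $f_c$ and $g_{j,c}$ over $\mathbb F_p$ of degree less than $N$, for $c\in[\sigma]$ and $j\in[h]$. Suppose further that the $g_{j,c}$ are given as lists of $s$ nonzero coefficients in total. Then, we can compute all $h$ sums $\sum_cf_c\,g_{j,c}$ in time*
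$$O\big((h+N^\delta)N^{1+\eta}+sN^{1/4}\big).$$

*Proof.* Take $K$ from Theorem 4.1 for $\gamma':=\gamma/2$, and set
$$K':=\max(K,8),\qquad\varepsilon:=\frac{\gamma}{8K'},\qquad r:=\lceil K'/\delta\rceil,\qquad B:=\lceil N^{1/r}\rceil .$$
The value $r$ is a constant with $8\le r\le2K'/\delta$. Hence, we have
$$(2B)^r=O(N),\qquad(2B)^K=O(N^\delta),\qquad\sigma\le B^{\gamma/2}.\tag{1}$$
We compute $\xi$ and $V=S+UC$ using Theorem 3.1 in $O(N)$ time.

Writing exponents in base $B$, we view each input as a polynomial in $r$ variables with individual degrees less than $B$. Every product then has individual degrees less than $2B$. It thus suffices to evaluate the sums on the grid $\{\xi^u:u\in[2B]\}^r$. From these values, we interpolate along each axis and substitute $x^{B^{i-1}}$ for the $i$-th variable, using $\tilde O(N)$ time per sum.

We identify polynomials with their coefficient vectors and write $\circ$ for the entrywise product. The values that we seek are
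$$z_j:=\sum_c\hat f_c\circ\big(V^{\otimes r}g_{j,c}\big),\qquad\text{where }\hat f_c:=V^{\otimes r}f_c .$$
As $V-S=UC$, a telescoping sum gives
$$V^{\otimes r}=S^{\otimes r}+\sum_{i=1}^rS^{\otimes(i-1)}\otimes(UC)\otimes V^{\otimes(r-i)}.\tag{2}$$

For an index $w\in[2B]^{r-1}$, we write $(w;u)$ for the index obtained by inserting $u$ at the $i$-th axis. The algorithm proceeds as follows.

> 1. Compute all vectors $\hat f_c$.
> 2. For each $j$, initialize $z_j\gets\sum_c\hat f_c\circ(S^{\otimes r}g_{j,c})$.
> 3. For each axis $i\in\{1,\dots,r\}$:
>    - (a) For all $j$ and $c$, compute the *compressed transform* $y_{j,c}:=\big(S^{\otimes(i-1)}\otimes C\otimes V^{\otimes(r-i)}\big)g_{j,c}$.
>    - (b) For each $w\in[2B]^{r-1}$, form the $h\times\sigma\rho$ matrix $A_w$ and the $\sigma\rho\times2B$ matrix $F_w$ given by
>      $$A_w[j,(c,v)]:=y_{j,c}(w;v),\qquad F_w[(c,v),u]:=U[u,v]\cdot\hat f_c(w;u).$$
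>      Add $(A_wF_w)[j,u]$ to $z_j(w;u)$ for all $j$ and $u$.

For the correctness, observe that
$$(A_wF_w)[j,u]=\sum_c\hat f_c(w;u)\sum_vU[u,v]\,y_{j,c}(w;v).$$
This is exactly the contribution of the $i$-th summand of (2) to $z_j(w;u)$. Step 2 accounts for the term $S^{\otimes r}$.

We proceed to the running time. Step 1 takes $\tilde O(\sigma N)=\tilde O(N^{1+\delta})$ time. Each column of $S^{\otimes r}$ has $O(N^{1/8})$ nonzero entries, so Step 2 takes $O(hN+sN^{1/8})$ time.

**Claim 5.2.** *Step 3(a) takes $\tilde O(hN)+O(sN^{1/4})$ time.*

*Proof.* Each vector $y_{j,c}$ has $O(\rho B^{r-1})=O(N/B^\gamma)$ entries. By (1), these vectors have $O(hN)$ entries altogether.

We first apply $S^{\otimes(i-1)}\otimes C\otimes I$, one nonzero coefficient at a time, and store the results in dense arrays. A column of this matrix has $O(N^{1/8}\rho)=O(N^{1/4})$ nonzero entries because $r\ge8$. We then apply $V$ along each of the last $r-i$ axes by fast multipoint evaluation. This takes time near-linear in the total size of the arrays. ◁

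**Claim 5.3.** *Step 3(b) takes $O((h+N^\delta)N^{1+\eta})$ time.*

*Proof.* By (1), the inner dimension is $\sigma\rho=O(B^{1-\gamma/2})$. Hence, Theorem 4.1 with $X=2B$ computes $A_wF_w$ in $O((h+N^\delta)B^{1+\eta})$ time. This bound also covers forming the two matrices, which takes $O(hB+B^2)$ time. There are $O(N/B)$ choices of $w$. ◁

As there are only $r=O(1)$ axes, the claimed running time follows. ∎

## 6 Algorithm: Pattern Matching with Mismatches

We now prove the main theorems, with $\varepsilon$ taken from Theorem 5.1. We may assume that $m$ exceeds a sufficiently large constant, since otherwise the naive algorithm takes $O(n)$ time.

### 6.1 Computing Distances in the Periodic Case

We extend each string $X$ in both directions with a blank symbol. For an integer $\ell\ge1$, an *$\ell$-defect* of $X$ is an integer $i$ with $X[i]\ne X[i-\ell]$. Strings with few defects give rise to sparse polynomials through the difference trick of [GU18, CKP19].

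**Lemma 6.1** (`PeriodicDistances`). *Let $\ell\le m$, and let $T_0,\dots,T_{h-1}$ denote strings with lengths between $m$ and $2m$. Suppose that $P$ and each $T_j$ have at most $D$ $\ell$-defects. Then, we can compute the Hamming distances between $P$ and all length-$m$ fragments of all $T_j$ in time*
$$O\Big((h+m^\delta)\,m^{1+\eta}\Big(1+\frac D{m^{1/2+\varepsilon\delta}}\Big)\Big).$$

*Proof.* Set $N:=3m$. By the prime number theorem for arithmetic progressions, there is a prime $p\in(N,2N]$ with $p\equiv1\pmod{4t}$, and a sieve finds it in $\tilde O(m)$ time. For each character $c$, define the following polynomials over $\mathbb F_p$, both of degree less than $N$:
$$f_c:=(1-x^\ell)\sum_{i:\,P[i]=c}x^{m-1-i},\qquad g_{j,c}:=(1-x^\ell)\sum_{i:\,T_j[i]=c}x^i .$$

Each defect accounts for at most two nonzero coefficients. Thus, the $f_c$ have at most $2D$ nonzero coefficients in total, and so do the $g_{j,c}$ for each fixed $j$. We list these coefficients by character in $\tilde O((h+1)m)$ time.

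The coefficient of $x^{m-1+i}$ in $(1-x^\ell)^{-2}\sum_cf_cg_{j,c}$ is the number of matches between $P$ and $T_j[i\,..\,i+m)$, reduced modulo $p$. This number is at most $m<p$, and division by $1-x^\ell$ takes $O(m)$ time. Hence, it suffices to compute the sums $\sum_cf_cg_{j,c}$.

Set $\theta:=m^{1/2-\varepsilon\delta}$. We call a character $c$ *heavy* if $f_c$ has at least $\theta$ nonzero coefficients, and *light* otherwise. This classification depends on the pattern only.

For light characters, we multiply term by term, in $O(hD\theta)$ time overall.

There are at most $2D/\theta$ heavy characters. We partition them into $O(1+D/m^{1/2+\varepsilon\delta})$ groups of size at most $m^{2\varepsilon\delta}$ and call `SparseSums` from Theorem 5.1 once per group. The parameters $s$ of these calls sum to at most $2hD$. As $\varepsilon\delta\le1/4$, the terms $sN^{1/4}$ sum to $O(hD\theta)$.

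Since $D\theta=m\cdot D/m^{1/2+\varepsilon\delta}$, the total running time is as claimed. ∎

*Proof of Main Theorem 2.* Set $T_j:=T[jm\,..\,\min(n,(j+2)m))$ for every $j\ge0$ with $jm\le n-m$. These $h\le n/m$ fragments contain all length-$m$ fragments of $T$. Each of them, as well as $P$, has at most $2k+1$ $1$-defects. As $m^\delta\le n/m$, Lemma 6.1 yields the claim. ∎

### 6.2 Computing Occurrences in the General Case

We first discard most positions using a coarse approximation in the style of Karloff [Kar93].

**Lemma 6.2** (`Candidates`). *In $O(n\log^3m)$ time, we can compute a set $\mathcal C$ with $\mathrm{Occ}^H_k(P,T)\subseteq\mathcal C\subseteq\mathrm{Occ}^H_{2k}(P,T)$.*

*Proof.* Set $L:=\lceil\log_2(m+1)\rceil$ and pick a prime $\pi\in[2L,4L]$. We interpret the $L$ bits of each character as the coefficients of a polynomial over $\mathbb F_\pi$. The polynomials of two distinct characters agree at fewer than $\pi/2$ points.

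For each $u\in\mathbb F_\pi$, we replace every character of $P$ and $T$ by the value of its polynomial at $u$. We compute all Hamming distances for the resulting strings using $\pi$ convolutions, each in $O(n\log m)$ time. At position $i$, the average of these distances over $u$ lies between $d_i/2$ and $d_i$. We return the positions where the average is at most $k$. ∎

The remaining case distinction is that of Clifford et al. [CFPSS16]. We make it once for the entire text, so that all pieces of the text share the same polynomials $f_c$.

*Proof of Main Theorem 1.* We compute $\mathcal C$ using Lemma 6.2 and call its elements *candidates*.

If every two candidates are more than $k$ apart, then $|\mathcal C|\le n/k+1$. We verify each candidate using Fact 2.1, in $O(n)$ time overall.

Otherwise, we fix two candidates $i$ and $i+\ell$ with $1\le\ell\le k$. For each $j$ such that $\mathcal C$ intersects $[jm,(j+1)m)$, let $T_j$ denote the shortest fragment of $T$ that contains the length-$m$ fragments starting at all candidates in this interval. There are $h\le n/m$ such strings $T_j$, each of length between $m$ and $2m$.

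**Claim 6.3.** *The pattern $P$ and each string $T_j$ have at most $20k$ $\ell$-defects.*

*Proof.* For $\ell\le a<m$, the candidate $i$ aligns $P[a]$ with $T[i+a]$, and the candidate $i+\ell$ aligns $P[a-\ell]$ with the same character. Hence, $P[a]\ne P[a-\ell]$ forces a mismatch in one of these two alignments, each of which has at most $2k$ mismatches. Including the defects that involve a blank, $P$ has at most $4k+2\ell\le6k$ defects.

A substitution creates at most two defects. Thus, the length-$m$ fragment starting at any candidate has at most $6k+4k=10k$ defects.

Finally, $T_j$ is covered by the fragments starting at its first and its last candidate. Consider a defect $a$ of $T_j$. At least one of the positions $a$ and $a-\ell$ lies in one of these two fragments. The other position either lies in the same fragment or is blank for that fragment. In both cases, we obtain a defect of that fragment, so $T_j$ has at most $20k$ defects. ◁

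We call `PeriodicDistances` from Lemma 6.1 with $D=20k$ and report the candidates whose distance is at most $k$.

For the correctness, observe that every $k$-mismatch occurrence starts at a candidate and that we compute the exact distance for every candidate.

For the running time, we have $h+m^\delta\le2n/m$. Hence, the call takes $O\big(nm^\eta(1+k/m^{1/2+\varepsilon\delta})\big)$ time, which dominates all other steps. ∎
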